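# Simply connected finite H-spaces are parallelizable manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every simply connected finite H-space is homotopy equivalent to a closed, smooth, parallelizable manifold. No associativity is assumed, even in homology. This removes the exception in dimensions $4k+2$ from Browder's theorem of 1962. The proof compares the Kervaire quadratic form with an algebraic quadratic form on the cohomology ring, using framings adapted to the multiplication.

## 1. Introduction

A finite H-space is a connected finite complex $X$ with a unital multiplication $\mu\colon X\times X\to X$. It is an old question whether such a space has the homotopy type of a closed smooth manifold. Browder proved that $X$ satisfies Poincaré duality [Br1], and Browder and Spanier proved that its top cell splits off stably [BS]. Browder deduced that a simply connected finite H-space is equivalent to a smooth manifold, provided its dimension is not $2$ modulo $4$ [Br2]. In the remaining dimensions there is an Arf invariant obstruction.

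Later work on the smooth problem uses additional structure. Pedersen treated H-spaces admitting suitable circle fibrations [Pe]. Bauer, Kitchloo, Notbohm and Pedersen used such fibrations and the theory of $p$-compact groups to prove that finite *loop* spaces are parallelizable manifolds [BKNP]. A general H-space has no classifying space or maximal torus, so that argument is unavailable. For topological manifolds, under hypotheses on the fundamental group, see [CW].

In this paper we settle the simply connected problem.

**Theorem 1.1.** *Every simply connected finite H-space is homotopy equivalent to a closed, smooth, parallelizable manifold.*

An H-space with fundamental group $\mathbb Z^j$ is equivalent to the product of a torus and its universal cover. The theorem therefore extends to torsion-free fundamental groups. We do not treat fundamental groups with torsion.

If $X$ has formal dimension $n$, a *framing* is a stable map $\varphi\colon S^n\to X_+$ of degree one. For $n=2m$ it determines a quadratic refinement of the intersection form [Bn],
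$$q\colon H^m(X;\mathbb F_2)\longrightarrow \pi^s_{2m}K(\mathbb F_2,m)=\mathbb F_2,\qquad q(y)=y\circ\varphi .$$
Theorem 1.1 reduces to the following statement.

**Theorem 1.2** (Propositions 4.1 and 5.1). *Let $X$ be a simply connected finite H-space of dimension $2m$, with $m$ odd and $m\ne3,7$. Then $X$ has a framing for which $\operatorname{Arf}(q)=0$.*

In §2 we give the reduction and set up a calculus of secondary operations. Changes of framing define local systems of spheres, whose Thom spectra control the error terms in this calculus. In §3 we construct an algebraic form $q_0$ of Arf invariant zero. The difference $q-q_0$ is dual to a class $w$, and $\operatorname{Arf}(q)=q_0(w)$.

When $X$ has $2$-torsion, we show in §4 that $q_0(w)=0$, by translating along a cohomology class with nonzero square. When there is no $2$-torsion, we show in §5 that $q_0(w)=1$ would factor the top class as $wy$, with both factors fixed by the total Steenrod square. The coproduct of this factorization gives a contradiction. The idea of computing coproducts of secondary operations goes back to work such as [Za, Li].

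## 2. Framings and secondary operations

Throughout, $X$ is a simply connected finite H-space of formal dimension $n>0$. Cohomology has coefficients in $\mathbb F_2$, and classes may be inhomogeneous. We write $H=H^*(X)$, $I$ for its augmentation ideal, $\tau$ for its top class, and $\Delta=\mu^*$. A class is *invariant* if it is fixed by the total square $Sq$.

A framing defines integration maps $\int\colon E^*(P\times X)\to E^{*-n}(P)$ in every cohomology theory $E$. In particular, $\int$ commutes with $Sq$, and $\int y^2=0$ for $y\in H$.

### 2.1. The reduction to the Arf invariant

*Proof of Theorem 1.1 from Theorem 1.2.* Since $\pi_2X=0$ [Br1], the only case with $n<5$ is $S^3$. For $n\ge5$, a framing gives a degree one normal map $M\to X$ with $M$ stably framed, and we apply simply connected surgery [Br3].

There is no obstruction for $n$ odd. For $4\mid n$ both signatures vanish: $M$ is stably framed, and $H^*(X;\mathbb Q)$ is exterior on odd generators. For $n=2m$ with $m$ odd, the obstruction is $\operatorname{Arf}(q_M)+\operatorname{Arf}(q)$. If $m=3$ or $7$, we can cancel it by adding a framed $S^m\times S^m$. Otherwise choose the framing of Theorem 1.2, and add a second copy of $M$ mapped to a point.

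Thus $X$ is equivalent to a stably parallelizable manifold. By [BK], this manifold is parallelizable if $n\in\{1,3,7\}$, if $n$ is even and the Euler characteristic vanishes, or if $n$ is odd and $\frac12\dim H$ is even. The Euler characteristic vanishes, and $\dim H$ is a power of two by Borel's structure theorem. If $\dim H=2$, then $n=3$ or $7$ by [Ad]. ∎

### 2.2. Classes with bounded Steenrod squares

Let $Z$ be a finite complex. Say that $y\in H^*(Z)$ has *type $(a,b)$* if $y\in H^{\le a}(Z)$ and $Sq\,y\in H^{\le b}(Z)$. The following groups record such a class together with a null-homotopy of its higher squares. We regard $H^{\ge b}$ as $H^*/H^{<b}$.

**Lemma 2.1.** *There are natural groups $\Gamma_{a,b}(Z)$ with the following properties.*

1. *There is an exact sequence*
$$0\to H^{\ge b}(Z)/Sq\,H^{\le a}(Z)\xrightarrow{\ \iota\ }\Gamma_{a,b}(Z)\to\{\text{classes of type }(a,b)\}\to0 .$$
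2. *There are compatible maps increasing $a$ and $b$, commutative and associative products $\Gamma_{a,b}\otimes\Gamma_{a',b'}\to\Gamma_{a+a',b+b'}$, maps $\pi^j(Z)\to\Gamma_{j,j}(Z)$ from stable cohomotopy, and integrals $\Gamma_{a,b}(P\times X)\to\Gamma_{a-n,b-n}(P)$. If $\tilde y$ lifts $y$, then $\tilde y\,\iota(\eta)=\iota(Sq(y)\eta)$.*
3. *Each $y\in H^{\le a}(Z)$ has a natural lift $s(y)\in\Gamma_{a,2a}(Z)$. Writing $y_a$ for the component of degree $a$, we have*
$$s(yy')=s(y)s(y'),\qquad s(y+y')=s(y)+s(y')+\iota(y_ay'_a).$$

*Proof.* Put $\mathbf H=H\mathbb F_2$, $\mathbf k=\mathbf H^{hC_2}$ and $\mathbf K=\mathbf H^{tC_2}$. Then $\pi_*\mathbf K=\mathbb F_2[t^{\pm1}]$ with $t\in\pi_{-1}$. The Tate-valued Frobenius $\Phi\colon\mathbf H\to\mathbf K$ is an $E_\infty$ map inducing $\sum Sq^jt^{-j}$ [NS, §IV.1]. Let $G_{a,b}$ be the pullback of
$$\bigoplus_{i\le a}\Sigma^i\mathbf H\xrightarrow{\ \sum t^{-i}\Phi\ }\mathbf K\xleftarrow{\ t^{-b}\ }\Sigma^b\mathbf k .$$
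Under $\mathbf K^0(Z)\cong H^*(Z)$, the two maps are $Sq$ and the inclusion of $H^{\le b}(Z)$. The Mayer–Vietoris sequence gives (1) for $G^0_{a,b}(Z)$, with $H^{<a}$ in the denominator. Define
$$\Gamma_{a,b}(Z)=G^0_{a,b}(Z)/\iota(Sq\,H^a(Z)).$$

The maps in (2) come from the $E_\infty$ structures, after choosing homotopies between constants, such as $t^{-i}t^{-j}\simeq t^{-i-j}$. Two choices differ by a multiple of $t^{-i-j-1}$. This changes the result by terms $\iota(Sq\,z)$, where the degree of $z$ is at most the first index of the target. Such terms vanish in $\Gamma$. So the maps are independent of the choices and inherit the required identities. The formula for $\tilde y\,\iota(\eta)$ is linearity of the connecting map.

For $y$ homogeneous of degree $j$, the equivariant square $y\otimes y$ is a section of $((\Sigma^j\mathbf H)^{\otimes2})^{hC_2}$. Its image in the Tate construction is canonically and multiplicatively identified with the Tate diagonal of $y$. Multiplication and the Thom isomorphism map this spectrum to $\Sigma^{2j}\mathbf k$, and we obtain $s(y)\in\Gamma_{j,2j}(Z)$. The cross term of the equivariant square is the transfer of $y\otimes y'$, which gives $\iota(yy')$. For general $y$, sum over its components. ∎

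Suppose $y$ has type $(a,b)$ with $b\le 2a$. A lift $\tilde y\in\Gamma_{a,b}$ is *normalized* if it maps to $s(y)$. By (1), normalized lifts exist, and any two differ by $\iota(\eta)$ with $\eta\in H^{<2a}$.

Now let $n=2m$. For $y\in H^{\le m}$ define
$$q(y)=\int s(y)\in\Gamma_{-m,0}(*)=\mathbb F_2 .$$
This is quadratic, with polar form $\int yy'$. On $H^m$ it factors through a nonzero homomorphism from $\pi_n^sK(\mathbb F_2,m)$, so it agrees with the form of §1.

Write $D_2Y=(Y\wedge Y)_{hC_2}$. Its cohomology is spanned by transfers and the classes $t^iP(y)$, where $P$ is the external square.

**Lemma 2.2.** *There is a functional on $H^n(D_2X_+)$ which vanishes on the images of positive Steenrod operations, sends $\operatorname{tr}(y\otimes y')$ to $\int yy'$, and sends $t^{n-2|y|}P(y)$ to $q(y)$.*

*Proof.* The equivariant maps $\operatorname{diag}\circ\varphi$ and $(\varphi\wedge\varphi)\circ\operatorname{diag}$ from $S^n$ to $X_+\wedge X_+$ agree on geometric fixed points. Their difference is therefore an element of $\pi_nD_2X_+$, the geometric Hopf invariant [CR]. Evaluate on this element. The second map is nonequivariantly null, which gives the formula for transfers. Its composite with $y\wedge y$ is equivariantly null, because $y\circ\varphi$ is null as a map to $\Sigma^{|y|}\mathbf H$. This gives the other formula. ∎

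### 2.3. Families of self-equivalences

Let $Z$ be connected and let $g\in\pi^0(Z)$ have degree one. Its image in $\Gamma_{0,0}(Z)$ is $1+\iota(\kappa(g))$ for a unique class $\kappa(g)=\sum_{i>0}\kappa_i(g)$. By Lemma 2.1, $\kappa(gg')=\kappa(g)+\kappa(g')$.

**Lemma 2.3.** *The map $\tilde H^*(\mathbb RP^\infty)\to H^*(Z)$ sending $t^i$ to $\kappa_i(g)$ commutes with Steenrod operations. In particular, $Sq^{-1}\kappa=\sum_{p\ge1}\kappa_{2^p-1}$.*

*Proof.* By construction, $\kappa_i(g)$ is the functional operation $Sq^{i+1}$ on $g-1$. The unit $g$ defines a local system $\Sigma Z\to BGL_1S$. Its Thom spectrum is the colimit of this local system [ABGHR], which is the cofiber of $g-1\colon\Sigma^\infty Z\to S$. So $\kappa_i$ desuspends the Stiefel–Whitney class $w_{i+1}$. On a suspension, Wu's formula becomes $Sq^a\kappa_i=\binom ia\kappa_{i+a}$. The last assertion follows from $Sq\sum_{p\ge1}t^{2^p-1}=\sum_{i\ge1}t^i$. ∎

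A *family* over $P$ is a map $f\colon P\times X\to X$ such that each $f_p$ is an equivalence of degree one. Put $\hat f=(\mathrm{pr},f)$. By Poincaré duality, every stable map $P_+\wedge S^n\to X_+$ is obtained from $\varphi$ by multiplication by a unique element of $\pi^0(P\times X)$. Applying this to $\hat f^{-1}\varphi$ gives a unit $J(f)$ satisfying
$$\int J(f)\,\hat f^*\xi=\int\xi,\qquad J(ff')=\hat f'^*J(f)\cdot J(f'). \tag{2.4}$$
The first identity holds in every cohomology theory, and hence in $\Gamma$. Replacing $\varphi$ by $g\varphi$ multiplies $J(f)$ by $f^*g/g$.

We regard $\mu$ as the family of left translations $L_a$. Let $\tilde\tau\in\pi^n(X)$ be the collapse onto the top cell.

**Lemma 2.5.**

1. *There is a framing for which $J(\mu)=1$ on $X\vee X$.*
2. *There is a framing for which $\int\mu^*\tilde\tau=1$ in $\pi^0(X)$.*
3. *The map $\zeta\mapsto(\zeta\otimes1)\Delta\tau$ is an isomorphism $H_j(X)\to H^{n-j}$.*

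*Proof.* We always have $J(\mu)(1,z)=1$. Changing the framing by $g$ multiplies $J(\mu)(a,1)$ by $g(a)$, which proves (1).

The map $i(a)=L_a^{-1}(1)$ is an equivalence. Applying (2.4) to the inverse family gives $\int\mu^*\tilde\tau=J(\mu^{-1})|_{X\times1}$. A change of framing multiplies this by $i^*g$, which proves (2). The same formula gives $\int(1\otimes z)\Delta\tau=i^*z$, which proves (3). ∎

## 3. The algebraic quadratic form

In this section we express $\operatorname{Arf}(q)$ in terms of one cohomology class. From now on $n=2m$, with $m$ odd and $m\ne3,7$. We may assume that $H^m\neq0$.

### 3.1. Generators

We use three structure theorems, none of which requires associativity of $\mu$.

- The algebra $H$ is a tensor product of algebras $\mathbb F_2[z]/(z^{2^a})$ (Borel; see [MM]).
- A decomposable primitive is a square [MM, 4.21].
- The module $QH=I/I^2$ is concentrated in odd degrees (Kane [Ka], following Lin [Li]).

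Thus $r=\dim QH$ is even. Since the relations in $H$ are squares, the module of differentials $\Omega^1_H$ is free on any minimal generating set.

Let $\nabla\colon H\to QH\otimes H$ be $\Delta$ followed by projection of the first factor. This derivation commutes with $Sq$. By Nakayama's lemma it induces an isomorphism $\Omega^1_H\cong QH\otimes H$. The next construction is a version of the Dynkin operator.

**Lemma 3.1.** *There is a graded section $\rho\colon QH\to I$ commuting with all the operations $Sq^{2i}$.*

*Proof.* Every derivation $\delta$ of $H$ is uniquely $e_\delta\nabla$, with $e_\delta\colon QH\otimes H\to H$ linear over $H$. Let $\mathcal E(y)=|y|y$, and put $\rho(\alpha)=e_{\mathcal E}(\alpha\otimes1)$. This is a section because $\mathcal E$ fixes classes of odd degree. Since $Sq\,\mathcal E\,Sq^{-1}=\mathcal E+Sq^1$, we have
$$Sq\,\rho(\alpha)=\rho(Sq\,\alpha)+e_{Sq^1}(Sq\,\alpha\otimes1).$$
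Take the components of odd degree. ∎

Put $V=\rho(QH)$. Choose a homogeneous basis $y_1,\dots,y_r$ of $V$ in order of increasing degree, and let $\partial_i=\partial/\partial y_i$. For degree reasons $\int\partial_iz=0$ for all $z$. If $\partial_iz=0$, then $z=\partial_i(y_iz)$, so $\int z=0$. In particular every $y_i$ has degree at most $m$, since otherwise the pairing on $H^m$ would vanish.

**Lemma 3.2.** *If $Sq^1=0$ on $H$, then $H=\Lambda V$, the subspace $V$ is stable under the Steenrod algebra, and $H^*(X;\mathbb Z)$ has no $2$-torsion.*

*Otherwise, the least degree of a nonzero element of $Sq^1H$ is $2k$ with $k$ odd. In that case $V^k$ contains a class with nonzero square, and all classes in $I$ of degree less than $k$ square to zero.*

*Proof.* A class $y$ of odd degree satisfies $y^2=Sq^1Sq^{|y|-1}y$. Moreover, a nonzero element of least degree in the image of the first nonzero Bockstein is primitive and is the image of a generator. It has even degree, so it is a square.

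If $Sq^1=0$, all squares in $I$ vanish, and hence so do all higher Bocksteins. Otherwise the least element of $Sq^1H$ is a square, of degree $2k$ say. Generators of degree less than $k$ square to zero by minimality, so its square root is indecomposable. ∎

**Lemma 3.3.** *We have $r\ge4$.*

*Proof.* Suppose $r=2$. If $H$ is exterior, both generators have degree $m$. The projective plane of $X$ then has a class of degree $m+1$ with nonzero square, and no cohomology in the intermediate degrees. This contradicts [Ad].

Otherwise $V$ is spanned by a class $x$ of degree $k\geq 3$ with $x^2\ne0$, together with $x'=Sq^{k-1}x$. Lemma 3.1 gives $x'^2=0$, so $x^4=Sq^2(x'^2)=0$. Hence $n=5k-1$ and $2k<m<3k-1$, a range in which $H$ vanishes. ∎

### 3.2. An invariant refinement of the intersection form

Suppose that $\delta$ is a derivation of $H$ with $\int\delta z=0$ for all $z$. Then
$$\int y\,\delta y=\sum_i\int(\partial_iy)^2\,y_i\,\delta y_i , \tag{3.4}$$
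because both sides are additive in $y$ and they agree on monomials. Put $D=y_1\partial_1$, so that $\int Dz=\int z$, and define
$$q_0(y)=\int y\,Dy\qquad(y\in H).$$

**Lemma 3.5.** *The form $q_0$ has polar form $\int yy'$ and satisfies $q_0(Sq\,y)=q_0(y)$. Its restriction to $H^m$ has Arf invariant zero.*

*Proof.* The polar form is $\int D(yy')=\int yy'$. With $L=\ker\partial_1$, both summands of $H=L\oplus y_1L$ are isotropic for the pairing, and $q_0$ vanishes on $L$. This gives the Arf invariant.

For invariance, apply (3.4) to $\delta=D+Sq^{-1}D\,Sq$. It suffices to show that $\int c^2z\,Dz=0$ for all $c$, when $z=y_i$ or $z=Sq\,y_i$. For $f\in V$, the expression $f\,Df$ is quadratic in the generators, so $\int c^2f\,Df=0$ since $r>2$.

Now $Sq\,y_i=f+f'$, with $f\in V$ and $f'=Sq^1f$. The mixed terms have odd degree. The class $f'$ is decomposable of degree at most $|y_r|+1$, so $c^2f'Df'$ is killed by $\partial_r$ and also integrates to zero. ∎

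### 3.3. The difference class

The function $q+q_0$ is linear on $H^{\le m}$. Hence there is a unique class $\nu=\sum_{j\ge m}\nu_j$ with
$$q(y)=q_0(y)+\int\nu y\qquad(y\in H^{\le m}).$$
Put $w=\nu_m$. Then
$$\operatorname{Arf}(q|_{H^m})=q_0(w). \tag{3.6}$$
Let $2^h$ be the largest power of two dividing $m+1$.

**Proposition 3.7.** *We have $\nu_j=0$ for even $j$, and every $\nu_j$ is killed by the odd squares. Moreover, $Sq^{2^i}w=0$ for $i\ne h$. If $m+1=2^h$, then $w$ is invariant.*

*Proof.* In $H^*(D_2X_+)$ we have
$$Sq\,P(y)=\sum_l(1+t)^{|y|-l}P(Sq^ly)+\sum_{l<l'}\operatorname{tr}(Sq^ly\otimes Sq^{l'}y),$$
and $t$ annihilates transfers. Lemma 3.5 therefore shows that Lemma 2.2 also holds with $q_0$ in place of $q$. Apply the difference of the two functionals to $Sq^a(t^{2j-n-a}P(y))$, where $|y|=n-j$. By duality,
$$\sum_l\binom{j-a-l}{a-2l}\chi(Sq^l)\,\nu_{j-l}=0\qquad(0<a\le2j-n), \tag{3.8}$$
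where $\chi$ is conjugation in the Steenrod algebra. For even $a$, the term $l=a/2$ has coefficient one. Induction on $a$ shows that the $\nu_j$ span a module over the Steenrod algebra.

We claim that $\nu_j=0$ whenever $2^p$ exactly divides $j+1$ and $j-2^p\ge m$. Take $a=2^p$ in (3.8). The term $l=0$ has coefficient one. The terms with $0<l\le2^{p-1}$ vanish by induction on $p$, which proves the claim.

The claim covers even $j$, and it covers $j=m+2^i$ for $i\neq h$. Finally, if $m+1=2^h$, then $Sq^{2^h}w=0$ by instability. ∎

## 4. H-spaces with 2-torsion

In this section we assume $Sq^1\ne0$ and use the framing of Lemma 2.5(1). Write $\kappa=\kappa(J(\mu))\in I\otimes I$.

**Proposition 4.1.** *For this framing, $q_0(w)=0$.*

Let $k$ be as in Lemma 3.2. Since $n\ge3k$, we have $k<m$. Some Borel generator $x_0$ of degree $k$ has nonzero square. Let $\beta\in H_k(X)$ and $u\in H_{2k}(X)$ be dual to $x_0$ and $x_0^2$ in the Borel monomial basis. Thus $u(c^2)=\beta(c)$ for $c\in H^k$. Put
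$$\partial_\beta=(\beta\otimes1)\Delta,\qquad \partial_u=(u\otimes1)\Delta .$$
Then $1+\epsilon\partial_\beta+\epsilon^2\partial_u$ is a ring homomorphism $H\to H[\epsilon]/(\epsilon^3)$.

The class $\beta$ vanishes on the images of positive Steenrod operations, because a class with zero square has Steenrod images with zero square.

### 4.1. The dimensions $2^{h+1}-2$

When $m+1$ is a power of two, the change of framing under translation contributes an extra term to the proof. We first show that this term vanishes. In this subsection, assume that $m+1=2^h$ and $q_0(w)=1$.

**Lemma 4.2.** *Let $f$ be a family over a connected finite complex $P$, with $f^*z=1\otimes z$ for all $z\in H$. Then $\kappa_m(J(f))=0$.*

*Proof.* If $w+z=Sq^{-1}z'$ with $z,z'\in H^{<m}$, then $q_0(w)=q_0(z')=0$. Hence $w\notin H^{<m}+Sq^{-1}H^{<m}$. By duality there is a class $y$ of type $(m,m)$ with $\int wy=1$.

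The class $w$ is invariant, so we can choose normalized lifts $\tilde w,\tilde y\in\Gamma_{m,m}(X)$. Their pullbacks along $f$ are again normalized. So $f^*\tilde w=\tilde w+\iota(\eta)$ and $f^*\tilde y=\tilde y+\iota(\eta')$, with $\eta,\eta'$ of degree less than $2m$. Write $\kappa^f=\kappa(J(f))$. Applying (2.4) to $\tilde w\tilde y$ shows that
$$\int\big(\kappa^fSq(wy)+\eta\,Sq\,y+w\eta'\big)$$
vanishes in positive degrees. The last two terms contribute only below degree $m$. By Lemma 2.3 and instability, the component of degree $m$ gives
$$\sum_{i=0}^m Sq^i\int\kappa^f_m\,(wy)_{n-i}=0. \tag{4.3}$$

Apply this to the family $f'(p,a)=L_a^{-1}f_pL_a$ over $P\times X$. It too acts trivially on cohomology, and (2.4) gives $\kappa^{f'}=(1\otimes\Delta)\kappa^f$. Define $\theta_i(z)=\int\Delta z\cdot(1\otimes(wy)_{n-i})$, so that $\theta_0=1$. Then (4.3) becomes
$$\kappa_m^f=\sum_{i>0}Sq^i(1\otimes\theta_i)\kappa^f_m .$$

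Put $C_{-1}=0$ and $C_N=\{z\in H:\Delta z-z\otimes1\in C_{N-1}\otimes I\}$. This filtration is exhaustive and stable under Steenrod operations, and $\theta_iC_N\subset C_{N-1}$ for $i>0$. If $\kappa^f_m$ lies in $H^*(P)\otimes C_N$, the last equation therefore puts it in $H^*(P)\otimes C_{N-1}$. So it vanishes. ∎

**Lemma 4.4.** *We have $(\beta\otimes1)\kappa_m=0$.*

*Proof.* Consider the family $\ell(a,b)=L_{ab}^{-1}L_aL_b$. Up to homotopy it fixes $1$ and is trivial over $X\vee X$. By (2.4) and the choice of framing, $J(\ell)$ restricts to $J(\mu)$ at the point $1$ of the fiber.

Pull $\ell$ back from $X\wedge X$ to $\Sigma\Omega X\wedge X=\Sigma B$, where $B=\Omega X\wedge X$. Its action on cohomology is a derivation $H\to\tilde H^*(B)\otimes I$ commuting with Steenrod operations. Let $U\subset\tilde H^*(B)$ be the span of its coefficients. Then $U$ is stable under Steenrod operations. It lies in $\sigma^*QH\otimes I$, where $\sigma^*$ is the cohomology suspension. It is spanned by the coefficients of the images of the generators $y_i$, so it lies in degrees less than $m-1$.

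Let $P$ be the fiber of the map $\Sigma B\to K$ to a product of Eilenberg–Mac Lane spaces which represents a basis of $U$. Over $P$ the family acts trivially on cohomology. Lemma 4.2, applied to a large finite skeleton, shows that $\kappa_m$ vanishes on $P$.

Write $\bar\kappa\in H^{m-1}(B)$ for the desuspension of $\kappa_m$. The Wang sequence of $\Omega K\to P\to\Sigma B$ shows that $\bar\kappa\otimes1$ is in the image of the Wang map $H^*(\Omega K)\to\tilde H^*(B)\otimes H^*(\Omega K)$. Restricting to $B\times *$ shows that $\bar\kappa$ lies in the subalgebra generated by $U$. By its degree, it is a sum of products of at least two elements of $U$. It also lies in $\sigma^*QH\otimes I$.

The subspace $\sigma^*QH$ consists of primitives and is closed under squaring, since $(\sigma^*z)^2=\sigma^*Sq^{|z|-1}z$. It is therefore the space of primitives of the Hopf algebra which it generates. The decomposable primitives of that Hopf algebra are the classes $\sigma^*Sq^{|z|-1}z$.

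Finally, $\sigma^*$ is injective on $QH$, because the Eilenberg–Moore spectral sequence for $\Omega X$ lies in even total degrees and collapses. So the image of $\kappa_m$ in $QH\otimes I$ is a sum of terms $Sq^{|z|-1}z\otimes z'$. The class $\beta$ annihilates their first factors. ∎

### 4.2. Translation along a square

*Proof of Proposition 4.1.* Suppose that $q_0(w)=1$. Choose $x\in V^k$ with $\beta(x)=1$, and put $y=xw$. Write $\Delta y=\sum_c c\otimes z_c$, where $c$ runs over the Borel monomials in some order.

Since $m<|y|<n$, we have $\int s(y)=0$. So (2.4) gives $\int J(\mu)s(\Delta y)=0$ in $\Gamma_{k-m,2k}(X)=H^{\ge2k}$. Expanding by Lemmas 2.1 and 2.3, we find in degree $2k$ that
$$\sum_{|c|=k}q(z_c)c^2+\sum_{c<c'}cc'\int z_cz_{c'}
=\Big[Sq\int\Big(\sum_{j>m}1\otimes\nu_j+\sum_{p\geq 1}\kappa_{2^p-1}\Big)\Delta y\Big]_{2k}. \tag{4.5}$$

We claim that $u$ annihilates the right side. A summand $\eta$ of degree $m+i$ in the inner parentheses contributes $Sq^{k-i}\int\eta\,\Delta x\,\Delta w$. Here $i$ is even, and the contribution vanishes unless $0\le i<k$. If $i=0$, then $m+1=2^h$ and $\eta=\kappa_m$. The value on $u$ is $\int y\,(\beta\otimes1)\kappa_m$, which vanishes by Lemma 4.4.

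If $i>0$, then $k-i$ is odd. By the Cartan formula it suffices to show that $Sq^a$ kills $x$, $w$ and $\eta$ for every odd $a<k$. For $x$ this follows from the choice of $k$. For $w$ and $\nu_j$ it is Proposition 3.7.

It remains to treat $Sq^a\kappa_{2^p-1}=\kappa_N=\kappa_{N/2}^2$, where $N=2^p+a-1$. Let $e$ be the number of ones in the binary expansion of $N$. Since $a-1$ is even, we have $2^e-1\le a<k$, and therefore $\kappa_{2^e-1}^2=0$. The class $t^{N/2}$ is a Steenrod image of $t^{2^e-1}$, so Lemma 2.3 gives $\kappa_{N/2}^2=0$. This proves the claim, and (4.5) yields
$$q(\partial_\beta y)=\int y\,\partial_uy . \tag{4.6}$$

Put $z=\partial_\beta w$. Then $\partial_\beta y=w+xz$ and $\partial_uy=x\,\partial_uw+z$. Consider the class $v=\int(1\otimes xw)\Delta w\in H^k$. The same vanishing of odd squares gives
$$v^2=Sq^kv=\int(1\otimes x^2w)\Delta w .$$
Evaluating on $u$ gives $\int xwz=\int x^2w\,\partial_uw$. So the right side of (4.6) is zero, and
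$$0=q(w+xz)=q_0(w+xz)+\int wxz=q_0(w)+q_0(xz).$$

We finish by showing that $q_0(xz)=0$. Since $\nabla$ commutes with $Sq$ and $QH$ is odd, the components of $\nabla$ preserve the property of being killed by all odd squares. Thus $z$ has this property, and so do the components of $\nabla z$. The latter have odd degree, so they square to zero. Each $\partial_iz$ is an $H$-linear combination of them, so $(\partial_iz)^2=0$.

Put $x'=Sq^{k-1}x\in V$. Then $Sq^1x'=x^2$ and $Dx'=0$. The derivation $\delta=x'[Sq^1,D]$ satisfies
$$\int\delta c=\int D(x^2c+x'Sq^1c)=\int Sq^1(x'c)=0$$
for all $c$. The term $\int z^2x\,Dx$ vanishes as in Lemma 3.5, and $Sq^1z=0$. Hence
$$q_0(xz)=\int x^2z\,Dz=\int x'z\,Sq^1Dz=\int z\,\delta z=0$$
by (3.4). This contradicts $q_0(w)=1$. ∎

## 5. H-spaces without 2-torsion

In this section we assume $Sq^1=0$, so that $H=\Lambda V$. We use the framing of Lemma 2.5(2).

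**Proposition 5.1.** *For this framing, $q_0(w)=0$.*

### 5.1. Invariance of the difference class

Proposition 3.7 leaves one operation on $w$ undetermined. We compute it by extending $q$ to Morava $E$-theory. At height one this resembles the classical $KO$-theoretic description of the Kervaire form in dimensions $8j+2$.

Let $E$ be the Lubin–Tate spectrum of the Honda formal group of height $h$ over $\mathbb F=\mathbb F_{2^h}$. Let $\mathfrak m=(2,u_1,\dots,u_{h-1})\subset\pi_0E$. The stabilizer group acts by $E_\infty$ maps [GH]. Give $E$ the Borel $C_2$-action of the central element $[-1]$, written $\xi\mapsto\bar\xi$, and let $\sigma$ be the sign representation.

**Lemma 5.2.** *The transfer induces an isomorphism $\pi_0E/\mathfrak m\cong\pi^{C_2}_{m-m\sigma}E$.*

*Proof.* By [HS, Theorem 1.2], the homotopy fixed point spectral sequence has $E_2$-page
$$\pi_0E[\bar u^{\pm1},u_{2\sigma}^{\pm1},a_\sigma]/(2a_\sigma),$$
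with generators in degrees $1+\sigma$, $2-2\sigma$ and $-\sigma$. Its differentials are generated by
$$d_{2^{l+1}-1}\big(u_{2\sigma}^{2^{l-1}}\big)=u_l\,\bar u^{2^l-1}a_\sigma^{2^{l+1}-1}\qquad(1\le l\le h,\ u_h=1).$$
In degree $m-m\sigma$ we have the multiples of $\bar u^iu_{2\sigma}^ja_\sigma^{2i}$, with $i>0$ and $i+2j=m$. Let $v$ be the $2$-adic valuation of $j$.

If $v<h$, only coefficients in $(2,u_1,\dots,u_v)$ can survive. These give boundaries, since $2^{v+1}$ divides $i+1$. If $v\ge h$, then $i+1$ is an odd multiple of $2^h$. The only surviving group is $\pi_0E/\mathfrak m$, at $i=2^h-1$.

Nothing survives in higher filtration in any degree. So $a_\sigma$ annihilates this group, and the transfer is onto. ∎

**Proposition 5.3.** *The class $w$ is invariant.*

*Proof.* Put $c=2^h$. By Proposition 3.7 we may assume $m+1\ge3c$, and we need only show that $Sq^cw=0$.

For $\xi\in E^m(X)$, integrate its norm $N\xi\in E_{C_2}^{m+m\sigma}(X)$. By Lemma 5.2 this defines $q_E(\xi)\in\mathbb F$. The function $q_E$ is invariant under the stabilizer group. The usual identities for the norm show that it is a quadratic form on $E^m(X)/\mathfrak m$, with polar form $\langle\xi,\eta\rangle=\int\bar\xi\eta$.

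Use periodicity to regard a class $\xi\in BP^j(X)$, with $j$ odd, as a class in $E^m(X)$. Then $q_E(\xi)$ depends additively on the image of $\varphi$ in $\pi_n^sY$, where $Y=\Omega^\infty\Sigma^jBP$. We have $\pi_nY=0$. For $j>m$, the suspension theorem gives $q_E(\xi)=0$. For $j=m$, the EHP sequence shows that $\pi_n^sY$ has order at most two. Both $q$ and $q_E$ are nonzero on the sum of the two spherical classes of $S^m\times S^m$, with its standard framing. Hence $q_E(\xi)$ is $q$ of the mod $2$ reduction of $\xi$.

Let $r_j$ be the Quillen operation dual to $t_1^j$, which covers $\chi(Sq^{2j})$. For each $\lambda\in\mathbb F$, some element of the stabilizer group acts on $BP$-classes modulo $\mathfrak m$ as $\sum\lambda^jr_j$. Lift a class $y\in H^{m-c}$ to $\xi\in BP^{m-c}(X)$. Invariance of $q_E$ gives
$$\sum_{j>0}\lambda^{2j}q_E(r_j\xi)+\sum_{i<j}\lambda^{i+j}\langle r_i\xi,r_j\xi\rangle=0 .$$
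This polynomial has degree at most $c=|\mathbb F|$, so its coefficients of $\lambda$ and $\lambda^c$ agree. Using $q_0(Sq^{-1}y)=q_0(y)=0$, we obtain
$$\int\bar\xi\,r_1\xi=(q+q_0)\big(\chi(Sq^c)y\big)=\int Sq^c(w)\,y .$$
It remains to show that this vanishes for every monomial $y$. Such a monomial has odd length.

Suppose the length is at least three. Take $\xi=\prod\xi_i$, a product of lifts of generators. Since $r_1$ is a derivation and $\xi_j^2=0$,
$$\bar\xi\,r_1\xi=\sum_i\bar\xi_i\,r_1\xi_i\prod_{j\ne i}(\bar\xi_j-\xi_j)\xi_j \pmod{\mathfrak m}.$$
The formal inverse agrees with the identity below degree $2^h$. Hence conjugation minus the identity raises skeletal filtration by at least $2c-2$, modulo $\mathfrak m$. Every term has filtration at least $2(m-c)+2+2(2c-2)>n$, and so vanishes.

Suppose instead that $y\in V$. We may assume that $\chi(Sq^c)y\in V^m$ is nonzero. The other $r-2$ generators then have total degree $c$, so $c>2$. The construction of $\rho$ in Lemma 3.1 applies to the exterior algebra $BP^*(X)/2$. It commutes with the $r_j$, because these preserve parity. Choose $\xi$ with reduction in its image. Modulo $2$, the class $r_1\xi$ is then a multiple of the generator of degree $m$, with coefficient in $\pi_{c-2}BP$. This coefficient vanishes modulo $\mathfrak m$, because $0<c-2<|v_h|$. ∎

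### 5.2. An invariant dual class

The following argument uses the moment map for the special linear group. For three-forms in six variables it is the endomorphism studied by Hitchin [Hi]. We need to divide it by two.

**Proposition 5.4.** *If $q_0(w)=1$, there is an invariant class $y\in H^m$ with $wy=\tau$.*

*Proof.* Work first over $\mathbb Z$, with a generic odd element $\omega=\sum_Sc_Sy_S$ of the exterior algebra on $y_1,\dots,y_r$. The numbers
$$T_{ij}(\omega)=\int\omega\wedge y_i\partial_j\omega$$
define an $SL_r$-equivariant map to $\mathfrak{gl}_r^\vee$. Identify $\mathfrak{gl}_r^\vee$ with $\mathfrak{gl}_r$ by the trace pairing.

For $i\ne j$, the form $\int\omega\wedge y_i\partial_j\omega'$ is symmetric on odd elements. Its diagonal in the monomial basis is zero, since $r>2$. So the polynomial $T_{ij}$ is divisible by two.

The entry $T_{ii}$ is a sum of terms $\pm c_Sc_{S^c}$, one for each unordered complementary pair. The sign depends on which member of the pair contains $i$, and is opposite for the two members. Hence
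$$\Theta=\tfrac12(T-T_{11}\cdot1)$$
is an integral polynomial map, equivariant modulo scalar matrices. Modulo two, $\Theta_{ii}$ is the sum of $c_Sc_{S^c}$ over the pairs separating $i$ from $1$. Both members of each pair have odd size. Reducing at $w$ therefore gives
$$T(w)=q_0(w)\cdot1,\qquad\operatorname{tr}\Theta(w)=q_0(w).$$

The endomorphism $\Theta=\Theta(w)$ of $V$ preserves degrees. The operator $Sq_t=\sum t^iSq^i$ lies in $SL_r(\mathbb F_2[t])$ and fixes $w$. Thus $Sq_t\Theta Sq_t^{-1}=\Theta+a(t)$ for a scalar polynomial with $a(0)=0$. Comparing eigenvalues shows that $a(t)$ is constant, hence zero. So $\Theta$ commutes with the Steenrod algebra.

Extend $\Theta$ to a derivation of $H$ and put $y=\Theta w$. Then $y$ is invariant, and $\int wy=\operatorname{tr}(\Theta\,T(w))=1$. ∎

### 5.3. The coproduct of the top class

On the augmentation ideal of an exterior algebra over $\mathbb F_2$, let $\gamma$ be the divided square. It vanishes on monomials and satisfies $\gamma(z+z')=\gamma(z)+\gamma(z')+zz'$. It therefore vanishes on every product of two elements of the augmentation ideal. In particular, it is natural on decomposables. On $I$ we have $q_0=\int\gamma$.

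**Lemma 5.5.** *Let $y\in H^m$ be invariant, with $wy=\tau$. Let $\zeta\in H_m(X)$ annihilate the images of positive Steenrod operations. Then*
$$\int w\cdot(\zeta\otimes1)\Delta\tau=\Big\langle\zeta,\int\big(\gamma(\Delta w)\,\Delta y+\Delta w\,\gamma(\Delta y)\big)\Big\rangle. \tag{5.6}$$

*Proof.* For $z\in H$, let $a(z)$ and $b(z)$ be the top degrees of $z$ and $Sq\,z$. Choose a basis of $I$ compatible with both resulting filtrations. Its tensor square is compatible with both filtrations of $I\otimes I$. We can therefore write
$$\Delta w=\sum w'\otimes w'',\qquad a(w')+a(w'')\le m,\qquad b(w')+b(w'')\le m .$$
Here two terms are $w\otimes1$ and $1\otimes w$, and the others have both factors in $I$. Write $\Delta y=\sum y'\otimes y''$ in the same way. Choose a normalized lift $\tilde z\in\Gamma_{a(z),b(z)}(X)$ of each factor $z$.

Let $\gamma_w$ be the sum of the pairwise products of the degree $m$ components of the terms $w'\otimes w''$. Then
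$$\gamma_w=\gamma(\Delta w)+q_0(w)(\tau\otimes1+1\otimes\tau). \tag{5.7}$$
By Lemma 2.1, $\sum\tilde w'\times\tilde w''+\iota(\gamma_w)$ is a normalized lift of $\Delta w$ to $\Gamma_{m,m}$. It differs from $\mu^*\tilde w$ by $\iota$ of a class of degree less than $2m$. The same statements hold for $y$.

An element of $\Gamma_{n,n}(X)$ is determined by its underlying class, so $\tilde w\tilde y=\tilde\tau$. Our choice of framing gives
$$\int\mu^*\tilde w\cdot\mu^*\tilde y=1\in\Gamma_{0,0}(X).$$
Expand the left side. The term with $w'=y'=1$ contributes $1$. In every other term, $\int\tilde w''\tilde y''=\iota(e)$ for some $e\in\mathbb F_2$, and the contribution is $\iota(e\,Sq(w'y'))$. The ambiguities in the normalized lifts contribute only below degree $m$.

Now evaluate the degree $m$ component on $\zeta$. We have $\zeta(Sq(w'y'))=\zeta(w'y')$. If this is nonzero, then $a(w'')+a(y'')\le m$. In that case $e=q(w''y'')$, because the lifts are normalized. We obtain
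$$\sum\zeta(w'y')\,q(w''y'')=\Big\langle\zeta,\int(\gamma_w\,\Delta y+\Delta w\,\gamma_y)\Big\rangle .$$

Substitute $q=q_0+\int\nu(-)$. The terms involving $\nu$ sum to the left side of (5.6). The form $q_0$ vanishes on $w''y''$ unless one factor is $1$. So the remaining terms sum to $\zeta(w)q_0(y)+\zeta(y)q_0(w)$. These cancel the contributions of $1\otimes\tau$ from (5.7) and its analogue for $y$. The terms involving $\tau\otimes1$ vanish for degree reasons. ∎

*Proof of Proposition 5.1.* Suppose $q_0(w)=1$, and choose $y$ by Proposition 5.4.

First assume that $V^m=0$. Then $w$ and $y$ are decomposable, so the integrand on the right of (5.6) is $\Delta(\gamma(w)y+w\gamma(y))$. This vanishes for degree reasons. By Lemma 2.5(3) there is a class $\zeta$ with $(\zeta\otimes1)\Delta\tau=y$. Since $\Delta\tau$ and $y$ are invariant, $\zeta$ annihilates the images of positive Steenrod operations. The left side of (5.6) is then $\int wy=1$, a contradiction.

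Now assume that $V^m\ne0$. Then $H^m$ has basis $y_r$ and $\tau'=y_1\cdots y_{r-1}$, and $q_0(w)=1$ forces $w=y_r+\tau'$. The invariant classes $w$ and $y$ span $H^m$, so we may take $y=\tau'$. Take $\zeta=\int w(-)$, so that $\zeta(w)=0$ and $\zeta(\tau')=1$.

Let $H'$ be the subalgebra generated by $y_1,\dots,y_{r-1}$; the integral vanishes on it. Write $\Delta w=w\otimes1+1\otimes w+R$. Both $R$ and $\Delta\tau'$ lie in $H'\otimes H'$. The left side of (5.6) is
$$e=\Big\langle\zeta,\int(1\otimes w)R\,\Delta\tau'\Big\rangle .$$
On the right we have $\gamma(\Delta\tau')=0$ and
$$\gamma(\Delta w)=\tau\otimes1+1\otimes\tau+w\otimes w+(w\otimes1+1\otimes w)R+\gamma(R).$$
The term $1\otimes\tau$ contributes $1$, the term $(1\otimes w)R$ contributes $e$, and the others contribute zero. Hence $e=1+e$, again a contradiction. ∎

By (3.6), Propositions 4.1 and 5.1 prove Theorem 1.2, and hence Theorem 1.1.

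## References

[Ad] J. F. Adams, *On the non-existence of elements of Hopf invariant one*, Ann. of Math. 72 (1960).

[ABGHR] M. Ando, A. J. Blumberg, D. Gepner, M. J. Hopkins and C. Rezk, *An ∞-categorical approach to R-line bundles, R-module Thom spectra, and twisted R-homology*, J. Topol. 7 (2014).

[BKNP] T. Bauer, N. Kitchloo, D. Notbohm and E. K. Pedersen, *Finite loop spaces are manifolds*, Acta Math. 192 (2004).

[BK] G. E. Bredon and A. Kosinski, *Vector fields on π-manifolds*, Ann. of Math. 84 (1966).

[Br1] W. Browder, *Torsion in H-spaces*, Ann. of Math. 74 (1961).

[Br2] W. Browder, *Homotopy type of differentiable manifolds*, Colloquium on Algebraic Topology, Aarhus, 1962.

[Br3] W. Browder, *Surgery on simply-connected manifolds*, Springer, 1972.

[BS] W. Browder and E. Spanier, *H-spaces and duality*, Pacific J. Math. 12 (1962).

[Bn] E. H. Brown, *Generalizations of the Kervaire invariant*, Ann. of Math. 95 (1972).

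[CW] S. Cappell and S. Weinberger, *Which H-spaces are manifolds? I*, Topology 27 (1988).

[CR] M. Crabb and A. Ranicki, *The geometric Hopf invariant and surgery theory*, Springer, 2017.

[GH] P. G. Goerss and M. J. Hopkins, *Moduli spaces of commutative ring spectra*, in Structured Ring Spectra, Cambridge, 2004.

[HS] J. Hahn and X. D. Shi, *Real orientations of Lubin–Tate spectra*, Invent. Math. 221 (2020).

[Hi] N. Hitchin, *The geometry of three-forms in six dimensions*, J. Differential Geom. 55 (2000).

[Ka] R. M. Kane, *Implications in Morava K-theory*, Mem. Amer. Math. Soc. 59 (1986), no. 340.

[Li] J. P. Lin, *Two torsion and the loop space conjecture*, Ann. of Math. 115 (1982).

[MM] J. W. Milnor and J. C. Moore, *On the structure of Hopf algebras*, Ann. of Math. 81 (1965).

[NS] T. Nikolaus and P. Scholze, *On topological cyclic homology*, Acta Math. 221 (2018).

[Pe] E. K. Pedersen, *Smoothing H-spaces*, Math. Scand. 43 (1978).

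[Za] A. Zabrodsky, *Secondary operations in the cohomology of H-spaces*, Illinois J. Math. 15 (1971).
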